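\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sl}{\Sigma_{\rm loc}}
\newcommand{\eps}{\varepsilon}

\title[Majorizing cascades for the Anderson model]{Majorizing cascades and the decay of eigenfunctions in the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound small fractional moments of the Green function of the Anderson model by those of a multiplicative cascade. For a potential with bounded density, in every dimension and at any disorder, we deduce that an eigenfunction can decay exponentially, or even as a stretched exponential, only if strong dynamical localization holds around its energy. We also show that these eigenfunctions have an exact deterministic rate of decay. The resulting localization length diverges at the boundary of the localized region.
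\end{abstract}

\maketitle

{\footnotesize
\noindent{\bf Short Title.} Majorizing cascades for the Anderson model

\noindent{\bf Key words and phrases.} Anderson model, dynamical localization, localization length, fractional moments, multiplicative cascades.

\noindent{\bf MSC 2020 subject classifications.} Primary 82B44; secondary 47B80, 60K35.
\par}

\section{Introduction}

Let $d\geq2$ and let $V=(V_x)_{x\in\Z^d}$ be i.i.d. real random variables. We assume that they have a bounded density $\rho$ and that $\E|V_0|^\alpha<\infty$ for some $\alpha>0$. The Anderson model is the self-adjoint operator
$$
H=H_0+V,\qquad (H_0f)(x)=\sum_{y\sim x}f(y),
$$
on $\ell^2(\Z^d)$, where $y\sim x$ means that $x$ and $y$ are nearest neighbors. For $z$ in the open upper half-plane $\C^+$, its Green function is
$$
G_z(x,y)=(H-z)^{-1}(x,y).
$$
We call $(E,\psi)$ an eigenpair if $\psi\in\ell^2(\Z^d)\setminus\{0\}$ and $H\psi=E\psi$.

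There are two classical notions of localization. \emph{Exponential localization} in an interval means that the spectrum there is pure point, with exponentially decaying eigenfunctions. The second notion involves an average over the disorder. Let $\Sl$ be the open set of those $E\in\R$ for which there exist $s\in(0,1)$ and $C,c,\delta>0$ with
\begin{equation}\label{eq:fm}
\E|G_z(0,x)|^s\leq Ce^{-c|x|}\qquad\text{for all } x\in\Z^d,\ z\in\C^+,\ |z-E|<\delta .
\end{equation}
Every compact $J\subset\Sl$ satisfies \emph{strong dynamical localization},
\begin{equation}\label{eq:dl}
\E\sup_{t\in\R}\big|\big(e^{-itH}1_J(H)\big)(0,x)\big|\leq Ce^{-c|x|},
\end{equation}
and exponential localization holds a.s. in $\Sl$ (cf. \cite{A,ASFH,AW}).

A basic question is whether the converse is true. Can there be a phase in which every eigenfunction decays exponentially while (\ref{eq:fm}) fails? Our main result rules this out.

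\begin{theorem}\label{th:main}
There is a constant $C_d$, depending only on $d$, such that almost surely every eigenpair $(E,\psi)$ with $E\notin\Sl$ satisfies
\begin{equation}\label{eq:slow}
\max_{|x|\geq L}|\psi(x)|\geq\exp\big(-e^{C_d\sqrt{\ln L}}\big)\qquad\text{for all large }L.
\end{equation}
In particular, almost surely, the following are equivalent for every eigenpair:
\begin{itemize}
\item[(a)] $|\psi(x)|=O(e^{-|x|^\delta})$ for some $\delta>0$;
\item[(b)] $\psi$ decays exponentially;
\item[(c)] $E\in\Sl$.
\end{itemize}
\end{theorem}

Thus the closed span of the exponentially decaying eigenfunctions is exactly the range of $1_{\Sl}(H)$. If exponential localization holds a.s. in an interval $I$, then the relatively closed set $I\setminus\Sl$ a.s. carries no spectral weight, and (\ref{eq:dl}) holds on all compact subsets of the rest of $I$.

In physics the two notions are commonly identified. However, del Rio, Jitomirskaya, Last and Simon \cite{DJLS} showed that for general potentials exponential localization is compatible with almost ballistic motion, because it says nothing about the prefactors in the decay. For random operators, the region of dynamical localization has been characterized by fast polynomial decay of fractional moments \cite{ASFH}, by slow averaged transport \cite{GK04}, and by decay of eigenfunction correlations with controlled prefactors \cite{GK06}. These are the closest results that we know of. Each of them assumes a bound which is averaged over the disorder or uniform over the eigenfunctions, whereas (a) concerns one eigenfunction in one sample.

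The method also gives the exact rate of decay.

\begin{theorem}\label{th:length}
There are deterministic norms $\gamma_E$ on $\R^d$, $E\in\Sl$, such that almost surely every eigenpair with $E\in\Sl$ satisfies
\begin{equation}\label{eq:shape}
\ln|\psi(x)|=-\gamma_E(x)+o(|x|),\qquad |x|\to\infty .
\end{equation}
If we set $\gamma_E=0$ for $E\notin\Sl$, then $E\mapsto\gamma_E(x)$ is continuous on $\R$ for every $x$.
\end{theorem}

So the localization length $1/\gamma_E(e_1)$ used in physics \cite{KM} exists, and it diverges at every boundary point of $\Sl$. In dimension one the rate is the Lyapunov exponent, see \cite{CS}, and lower bounds for eigenfunctions on strips are given in \cite{GS}. For $d\geq2$, a shape theorem for the Green function was proved by Zerner \cite{Z} at energies below the spectrum, where $G$ is a sum of positive terms. We are not aware of one inside the spectrum.

Both theorems rest on an idea of Comets and Vargas \cite{CV} for directed polymers. They cut the polymer into blocks and use the subadditivity of $u\mapsto u^s$ to dominate it by a cascade on a tree. This turns a stretched exponential bound into an exponential one, and for gaussian or bounded disorder it recovers the free energy as $s\downarrow0$. Theorem \ref{th:cascade} is a bound of this kind for the Green function, in which $s$ may tend to zero as the block grows. Theorem \ref{th:varfor} shows that it recovers $\gamma_E$.

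Outside $\Sl$ the cascade bound must fail at every scale, so that large boxes transmit with probability bounded below. To reach a typical eigenfunction from there, we show that $-\ln|G|$ behaves like a passage time, in spite of the cancellations in $G$. It satisfies an approximate triangle inequality (lemma \ref{lem:metric}), and an opaque shell stays opaque when the potential is changed on both sides of it (lemma \ref{lem:shell}). We can then follow the strategy of L. Chayes \cite{Ch} for critical first-passage percolation, where the order $e^{C\sqrt{\ln L}}$ was pointed out by Kesten \cite{K}.

Let us finally comment on the scope of the results. According to two recent preprints, for the uniform law the spectrum is pure point at every disorder when $d=2$ \cite{O1}, and has an absolutely continuous part at weak disorder when $d\geq3$ \cite{O2}. We use neither. Theorem \ref{th:main} does not exclude eigenfunctions which decay as slowly as (\ref{eq:slow}) requires. Nor does it exclude exceptional energies without spectral weight, which do produce transport in the random dimer model \cite{JSS}.

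\section{Notations and preliminaries}

We write $|x|$ for the supremum norm and $\Lambda_L=\{x\in\Z^d:|x|\leq L\}$. For $S\subset\Z^d$, let
$$
\partial S=\{(v,v'):v\in S,\ v'\notin S,\ v\sim v'\}.
$$
Let $\Gamma(S)$ be the set of all endpoints of these edges, and $\Gamma_L=\Gamma(\Lambda_L)$. We often omit $z$. We denote by $G^S$ the Green function of the restriction of $H$ to $S$, extended by zero. All these kernels are symmetric.

For finite $S$ and $x\in S$, the resolvent identity gives
\begin{equation}\label{eq:res}
G(x,y)=G^S(x,y)-\sum_{(v,v')\in\partial S}G^S(x,v)G(v',y).
\end{equation}
If moreover $y\notin S$, summation by parts over $S$ gives Green's formula
\begin{equation}\label{eq:green}
G(x,y)=\sum_{(v,v')\in\partial S}\big(G(x,v')G(v,y)-G(x,v)G(v',y)\big).
\end{equation}

Throughout, $z$ stays in a bounded set $\{|z|\leq R\}$, with $R$ arbitrary. The constants $c,C$ may change from line to line. In sections 2 to 4, constants and the meaning of ``large'' are uniform in such $z$. A probability depending on a scale $L$ is \emph{negligible} if it is $O(L^{-k})$ for every $k$.

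\subsection{Known facts on the Green function}

Let $\mu_x$ be the spectral measure of $H$ for the vector $\delta_x$. The three statements below come from \cite{AM} (see also \cite[Chapter 8]{AW}), \cite{SW} and \cite{JL} respectively.

\begin{theorem}\label{th:known}
{\rm (i)} For $s\in(0,1)$ there is $C_s<\infty$ such that for all $S\subset\Z^d$, $x,y\in S$ and $z\in\C^+$,
\begin{equation}\label{eq:apriori}
\E\big[\,|G^S_z(x,y)|^s\ \big|\ V_w,\ w\notin\{x,y\}\big]\leq C_s .
\end{equation}
{\rm (ii)} For fixed $(V_w)_{w\neq x}$, the measure $\int\mu_x\,\rho(V_x)\,dV_x$ is absolutely continuous.

\noindent{\rm (iii)} Almost surely, all eigenvalues of $H$ are simple.
\end{theorem}

When $S$ is finite, a given real number is a.s. not an eigenvalue of the restriction of $H$ to $S$. So $G^S_z$ and (\ref{eq:apriori}) extend to real $z$.

We call $z$ \emph{admissible} if $z\in\C^+$, or if $z=E$ is real and a.s. all the limits $G_E(x,y)=\lim_{\eta\downarrow0}G_{E+i\eta}(x,y)$ exist in $\C$. The identities (\ref{eq:res}), (\ref{eq:green}) and the bound $\E|G(x,y)|^s\leq C_s$ extend to admissible $z$.

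By Fubini's theorem, Lebesgue-almost every $E$ is admissible. So is every $E\in\Sl$. Indeed, $\|G_{E+i\eta}\delta_x\|$ increases as $\eta\downarrow0$, and its moment of order $s$ is bounded by (\ref{eq:fm}). Hence $\int(t-E)^{-2}\mu_x(dt)<\infty$ a.s., and $G_{E+i\eta}\delta_x$ converges in $\ell^2$. By Fatou's lemma, (\ref{eq:fm}) then holds for real $z$ near $E$ as well.

The next lemma is the usual spectral averaging argument \cite{SW}.

\begin{lemma}\label{lem:transfer}
Let $\mathcal P$ be a Borel set of pairs $(E,f)\in\R\times\C^{\Z^d}$, invariant under translations of $f$ and under multiplication of $f$ by nonzero scalars. Suppose that, for almost every $E$, we have $(E,G_E(0,\cdot))\in\mathcal P$ a.s. Then a.s. every eigenpair belongs to $\mathcal P$.
\end{lemma}

\begin{proof}
The ratio $u_{x,z}=G_z(x,\cdot)/G_z(x,x)$ does not depend on $V_x$. Let $\mathcal N_x$ be the set of $E$ such that the pointwise limit $u_{x,E+i0}$ does not exist, or $(E,u_{x,E+i0})\notin\mathcal P$. The boundary values of $G_z(x,x)$ are nonzero almost everywhere. Thus $\mathcal N_x$ is a.s. Lebesgue-null, by the hypothesis and Fubini's theorem. Since it does not depend on $V_x$, theorem \ref{th:known} (ii) gives $\mu_x(\mathcal N_x)=0$ for all $x$, a.s.

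Let $(E,\psi)$ be an eigenpair and choose $x$ with $\psi(x)\neq0$. Then $E$ is an atom of $\mu_x$, so $E\notin\mathcal N_x$. As $\eta\downarrow0$, the operator $-i\eta G_{E+i\eta}$ converges strongly to the eigenprojection, which has rank one. Therefore $u_{x,E+i0}=\psi/\psi(x)$.
\end{proof}

\subsection{Disjoint occurrence}

Let $\Lambda$ be finite and let $\mathcal E\subset\R^\Lambda$ be a Borel set. A set $W\subset\Lambda$ \emph{forces} $\mathcal E$ at $V\in\R^\Lambda$ if every $V'$ which agrees with $V$ on $W$ belongs to $\mathcal E$. We will use the van den Berg--Kesten--Reimer inequality \cite{R}, in the version for real variables from \cite{AGH}. It requires no monotonicity.

\begin{theorem}\label{th:bkr}
Under a product probability $\P$ on $\R^\Lambda$, the set of $V$ at which $k$ pairwise disjoint sets each force $\mathcal E$ has probability at most $\P(\mathcal E)^k$.
\end{theorem}

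\subsection{The Green function as a passage time}

For admissible $z$ and finite sets $A,B$, define
$$
T(x,y)=-\ln|G_z(x,y)|,\qquad T(A,B)=\min_{x\in A,\,y\in B}T(x,y).
$$

\begin{lemma}\label{lem:metric}
For all admissible $z$, all $x,y,w\in\Z^d$ and $t\geq0$,
\begin{align}
&\P\big(|G(x,y)|\geq e^{t}\big)\leq Ce^{-t/2},\label{eq:m1}\\
&\P\big(|G(x,w)|<e^{-t}|G(x,y)G(y,w)|\big)\leq8\|\rho\|_\infty e^{-t},\label{eq:m2}\\
&\P\big(|G(x,y)|<e^{-t}\big)\leq Ce^{-ct}\qquad\text{if }x\sim y\text{ or }x=y.\label{eq:m3}
\end{align}
\end{lemma}

\begin{proof}
The first bound is Markov's inequality. The other two events are defined by strict inequalities, so by Fatou's lemma it is enough to treat $z\in\C^+$.

Taking the Schur complement at the site $y$, we find complex numbers $\sigma,a,b,g$ which do not depend on $V_y$ and satisfy, with $\zeta=V_y-\sigma$,
$$
G(x,y)=a/\zeta,\qquad G(y,w)=b/\zeta,\qquad G(x,w)=g+ab/\zeta .
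$$
If $ab=0$, the event in (\ref{eq:m2}) does not occur. Otherwise it reads $|\zeta(1+\beta\zeta)|<e^{-t}$, where $\beta=g/(ab)$. One of $|1+\beta\zeta|$ and $|\beta\zeta|$ is at least $1/2$. In the first case $|\zeta|<2e^{-t}$, and in the second $|\zeta+1/\beta|<2e^{-t}$. This confines $V_y$ to a set of length at most $8e^{-t}$, which proves (\ref{eq:m2}).

For (\ref{eq:m3}), let $B$ consist of $x$, $y$ and all their neighbors. The restriction of $G$ to $B\times B$ is the inverse of the matrix
$$
F=(H-z)|_{B\times B}-\Theta,\qquad
\Theta(u,v)=\sum_{u'\sim u,\ v'\sim v}G^{\Z^d\setminus B}(u',v').
$$
Here $\Theta$ does not depend on $(V_v)_{v\in B}$, and it vanishes on the rows and columns $x,y$. By Cramer's rule, $G(x,y)=\pm P/\det F$ for a minor $P$ of $F$.

This minor is affine in each of the $n$ variables $V_v$, $v\in B\setminus\{x,y\}$. The coefficient of their product is $\pm1$; when $x\sim y$, this is because $F(x,y)=1$. Number these variables $V_1,\dots,V_n$. Factoring out leading coefficients one variable at a time, we get a.s.
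$$
P=\pm\prod_{i=1}^n(V_i-r_i),
$$
where $r_i\in\C$ does not depend on $V_1,\dots,V_i$. Hence $\P(|P|<\delta)\leq2n\|\rho\|_\infty\delta^{1/n}$. On the other hand, the entries of $F$ have a bounded moment of some positive order, by (\ref{eq:apriori}) and the assumption on $V_0$. So $\P(|\det F|>1/\delta)\leq C\delta^c$. We conclude by taking $\delta=e^{-t/2}$.
\end{proof}

Applying (\ref{eq:m2}) and (\ref{eq:m3}) along a lattice path, and (\ref{eq:m1}) for the negative part, we see that $T$ is a.s. finite and
\begin{equation}\label{eq:L2}
\big(\E\,T(x,y)^2\big)^{1/2}\leq C(1+|x-y|).
\end{equation}
For an integer $M$, let $\Omega_M$ be the event that, with $\Delta=\ln^2M$, all $x,y,w\in\Lambda_{M+1}$ satisfy
\begin{equation}\label{eq:Omega}
\begin{gathered}
T(x,y)>-\Delta,\qquad T(x,w)\leq T(x,y)+T(y,w)+\Delta,\\
T(x,y)\leq\Delta\quad\text{if }x\sim y\text{ or }x=y.
\end{gathered}
\end{equation}
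By lemma \ref{lem:metric} and a union bound, $\P(\Omega_M^c)$ is negligible.

\section{Majorizing Green functions with cascades}

Fix a norm $N$ on $\R^d$ and $\eps\in(0,1)$. In this section constants may depend on both. For large $L$, let
$$
D=\{x\in\Z^d:N(x)\leq L\},\qquad Q=\{0,\dots,\ell-1\}^d,
$$
where $\ell$ is the largest integer such that $N\leq\eps L$ on $\Lambda_\ell$. The weight of a block is
$$
X_L=\max_{x\in Q}\ \sum_{(v,v')\in\partial(x+D)}|G_z^{x+D}(x,v)| .
$$
By (\ref{eq:apriori}), $\E X_L^{1/2}\leq CL^{2d}$. Jensen's inequality then gives
\begin{equation}\label{eq:Xmom}
\E X_L^{\theta}\leq(CL^{2d})^{2\theta},\qquad0<\theta\leq1/2 .
\end{equation}
If $v\in S=x+D$, then (\ref{eq:res}) yields
$$
G^S(v,x)=G(v,x)+\sum_{(u,u')\in\partial S}G^S(v,u)G(u',x).
$$
We bound the factors $G^S(v,u)$ by (\ref{eq:apriori}) and Markov's inequality. For admissible $z$, outside an event of negligible probability, we obtain
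\begin{equation}\label{eq:XT}
\ln X_L\leq\ln^2L-\min_{x\in Q}T\big(x,x+\Gamma(D)\big).
\end{equation}

Put $s_0=\frac14\min(\alpha,\frac12)$ and $C_1=(d+1)/s_0$.

\begin{theorem}\label{th:cascade}
There are $K,L_0<\infty$ with the following property. For $L\geq L_0$ and $0<s\leq s_0$, let
$$
\kappa(z)=K\,L^{C_1s}\,\big(\E X_L^{2s}\big)^{1/2}.
$$
Then for $z\in\C^+$ and $y\in\Z^d$,
\begin{equation}\label{eq:cascade}
\E|G_z(0,y)|^s\leq C_s|Q|\,\kappa(z)^n,\qquad n=\Big\lfloor\frac{N(y)}{(1+3\eps)L}\Big\rfloor .
\end{equation}
The function $\kappa$ is continuous up to the real axis. In particular, $\kappa(E)<1$ implies $E\in\Sl$.
\end{theorem}

\begin{proof}
For $q\in\ell\Z^d$, let $m(q)=\E\max_{x\in q+Q}|G(x,y)|^s$. Note that $m(q)\leq C_s|Q|$.

Suppose that $N(y-q)\geq(1+3\eps)L$. Let $S$ be the set $q+Q+D$ together with its neighbors, and let $S^+$ be $S$ together with its neighbors. For large $L$ we have $y\notin S$. By (\ref{eq:res}),
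$$
\max_{x\in q+Q}|G(x,y)|\leq X\max_{u\in S}|G(u,y)|,
$$
where $X$ has the law of $X_L$ and depends only on the potential in $S$.

Let $\hat V$ be obtained from $V$ by resampling the potential in $S$ independently, and let $\hat G$ be its Green function. Then
$$
G(u,y)=\hat G(u,y)+\sum_{v\in S}G(u,v)(\hat V_v-V_v)\hat G(v,y).
$$
For $v\in S$ we also have $\hat V_v\hat G(v,y)=z\hat G(v,y)-\sum_{v'\sim v}\hat G(v',y)$. Therefore
$$
\max_{x\in q+Q}|G(x,y)|\leq XY\max_{v\in S^+}|\hat G(v,y)|,
$$
where
$$
Y=1+\sum_{u,v\in S}|G(u,v)|\,(2d+R+|V_v|).
$$

Given $\hat V$, the variables $(V_v)_{v\in S}$ are still i.i.d. with density $\rho$. By (\ref{eq:apriori}) and the Cauchy--Schwarz inequality, $\E[Y^{2s_0}|\hat V]\leq C|S|^2\leq L^{2d+2}$ for large $L$. Jensen's inequality gives $\E[Y^{2s}|\hat V]\leq L^{2C_1s}$ for all $s\leq s_0$. Since $X$ is independent of $\hat V$,
$$
\E\big[(XY)^s\,\big|\,\hat V\big]\leq L^{C_1s}\big(\E X_L^{2s}\big)^{1/2}.
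$$
As $\hat V$ has the law of $V$, we arrive at
\begin{equation}\label{eq:tree}
m(q)\leq L^{C_1s}\big(\E X_L^{2s}\big)^{1/2}\sum_{q':\ (q'+Q)\cap S^+\neq\emptyset}m(q').
\end{equation}
Every $q'\in\ell\Z^d$ in this sum satisfies $N(q'-q)\leq(1+3\eps)L$. The number of terms is thus bounded by a constant $K$ which depends on neither $L$ nor $s$. Starting from $q=0$, we may apply (\ref{eq:tree}) for $n$ generations, and (\ref{eq:cascade}) follows.

Finally, $X_L$ is a.s. continuous in $z$ at any given point of the closed half-plane, and the variables $X_L^{2s}$ are uniformly integrable by (\ref{eq:Xmom}). This proves the continuity of $\kappa$.
\end{proof}

\begin{rem}
With an equality, (\ref{eq:tree}) would be the recursion for the expected sum of the $s$-th powers of the weights in a cascade, as in \cite{CV}. Grouping the endpoints into cells, as Lacoin \cite{L} does for polymers, keeps the branching number bounded. The powers of $L$ then enter only through $L^{C_1s}$. Finite-volume criteria with fixed $s$ go back to \cite{ASFH}, and resampling is used for the same purpose in \cite{AENSS}.
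\end{rem}

We say that an admissible $z$ satisfies the crossing condition $\mathcal C(L,a,p)$ if
$$
\P\Big(\min_{x\in\Lambda_r}T(x,x+\Gamma_r)\leq a\Big)\geq p\qquad\text{for every integer }r\in[\ln L,L].
$$
The following consequence is close to the starting criterion of the bootstrap multiscale analysis \cite{GK01}.

\begin{corollary}\label{cor:cross}
There is $p_0>0$ such that, if $E\notin\Sl$ and $L$ is large, then $\mathcal C(L,4\ln^2L,p_0)$ holds for all admissible $z$ in a neighborhood of $E$. The neighborhood may depend on $L$.
\end{corollary}

\begin{proof}
Apply theorem \ref{th:cascade} at a scale $r\in[\ln L,L]$, with $N=|\cdot|$, $\eps=1/2$ and $s=1/\ln r$. Since $E\notin\Sl$, we have $\kappa(E)\geq1$. Hence, for $z$ close to $E$ and all of these finitely many $r$,
$$
\E X_r^{2s}\geq c_0:=\tfrac12K^{-2}e^{-2C_1}.
$$
By (\ref{eq:Xmom}), $\E X_r^{4s}$ is bounded uniformly in $r$. The Paley--Zygmund inequality gives $\P(X_r^{2s}\geq c_0/2)\geq2p_0$ for a constant $p_0>0$. On this event $\ln X_r\geq-C\ln r$. Since $Q\subset\Lambda_r$, the claim follows from (\ref{eq:XT}).
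\end{proof}

\section{Slow decay outside the localized region}

We begin with a deterministic lemma.

\begin{lemma}\label{lem:shell}
Let $S_1\subset S_2$ be finite sets with $\Gamma(S_1)\subset S_2$. Let $V,V'$ be two real potentials which agree on $S_2\setminus S_1$, with Green functions $G,G'$ at $z\in\C^+$. Let $x\in S_1$ and $y\notin S_2$, and suppose that $|G'(x,\cdot)|$ and $|G'(\cdot,y)|$ are at most $g$ on $\Gamma(S_1)\cup\Gamma(S_2)$. Then
$$
|G'(x,y)|\leq8g^2\,|\partial S_1|\,|\partial S_2|\max_{u\in\Gamma(S_1),\,v\in\Gamma(S_2)}|G(u,v)| .
$$
\end{lemma}

\begin{proof}
Let $\chi=1_{S_2\setminus S_1}$ and $J_i=H_01_{S_i}-1_{S_i}H_0$. We use the bilinear pairing $\langle f,h\rangle=\sum_vf(v)h(v)$.

Both $f=G'(x,\cdot)$ and $h=G'(\cdot,y)$ are annihilated by $H-z$ at the sites of $S_2\setminus S_1$. Hence $(H-z)\chi h=(J_2-J_1)h$, that is,
$$
GJ_2h=\chi h+GJ_1h,
$$
and likewise for $f$. Since $G$ is symmetric,
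\begin{align*}
\langle J_1h,GJ_2f\rangle-\langle J_1f,GJ_2h\rangle
&=\langle J_1h,\chi f\rangle-\langle J_1f,\chi h\rangle\\
&=\sum_{(v,v')\in\partial S_1}\big(h(v)f(v')-f(v)h(v')\big)\\
&\overset{(\ref{eq:green})}{=}G'(x,y).
\end{align*}
The functions $J_if$ and $J_ih$ are supported on $\Gamma(S_i)$ and have $\ell^1$ norm at most $2g|\partial S_i|$. The bound follows.
\end{proof}

Together with disjoint occurrence, this turns a crossing of small probability into a slightly more expensive crossing of probability close to one.

\begin{lemma}\label{lem:boost}
Let $M$ be large, $\Delta=\ln^2M$, $a\geq\Delta$ and $p\geq1/M$. Let $\emptyset\neq A\subset\Lambda_M$ and $\Gamma_M\subset B\subset\Lambda_{M+1}$. If $z$ is admissible and $\P(T(A,B)\leq a)\geq p$, then
$$
\P\big(T(A,B)>30a\Delta/p\big)
$$
is negligible, uniformly in $A,B,a,p$.
\end{lemma}

\begin{proof}
We will only use that $\P(T(A,B)<2a)\geq3p/4$. If $z$ is real, this holds at $z+i\eta$ for small $\eta$, and the conclusion passes to the limit by Fatou's lemma. So we may assume $z\in\C^+$.

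Let $\mathcal F\subset\R^{\Z^d}$ be the set of potentials for which
$$
\max_{x\in A,\,y\in B}|G(x,y)|\leq e^{-2a}\qquad\text{or}\qquad\max_{x,y\in\Lambda_{M+1}}|G(x,y)|\geq e^{\Delta}.
$$
It is closed, because pointwise convergence of potentials implies strong resolvent convergence. Let $\mathcal E\subset\R^{\Lambda_M}$ be the closed set of configurations all of whose extensions lie in $\mathcal F$. For large $M$,
$$
\P(\mathcal E)\leq\P(\mathcal F)\leq1-3p/4+\P(\Omega_M^c)\leq1-p/2 .
$$

Let $k=\lceil\Delta/p\rceil$ and $h=10a$, so that $(k+1)h\leq30a\Delta/p$. Consider $V\in\Omega_M$ with $T(A,B)>(k+1)h$. Put $t(x)=T(A,x)$ and
$$
S_j=\{x\in\Lambda_M:t(x)\leq jh\},\qquad1\leq j\leq k+1 .
$$
These sets contain $A$ and do not meet $B$. In particular $S_j\subset\Lambda_{M-1}$, so $\Gamma(S_j)\subset\Lambda_M$. By (\ref{eq:Omega}), $t$ changes by at most $2\Delta$ along an edge. Thus $|t-jh|\leq2\Delta$ on $\Gamma(S_j)$, and $\Gamma(S_j)\subset S_{j+1}$ for $j\leq k$. For $u\in\Gamma(S_j)$ and $v\in\Gamma(S_{j+1})$, (\ref{eq:Omega}) also gives
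$$
T(u,v)\geq t(v)-t(u)-\Delta\geq h-5\Delta .
$$

Now let $V'$ be any potential which agrees with $V$ on $S_{j+1}\setminus S_j$. If $|G'|<e^\Delta$ on $\Lambda_{M+1}\times\Lambda_{M+1}$, then lemma \ref{lem:shell} shows that for $x\in A$ and $y\in B$,
$$
|G'(x,y)|\leq CM^{2d}e^{2\Delta}e^{5\Delta-h}\leq e^{8\Delta-10a}\leq e^{-2a}.
$$
In every case $V'\in\mathcal F$. So each of the $k$ disjoint shells $S_{j+1}\setminus S_j$ forces $\mathcal E$ at $V$. By theorem \ref{th:bkr}, the probability in the statement is at most
$$
\P(\Omega_M^c)+(1-p/2)^k\leq\P(\Omega_M^c)+e^{-\Delta/2}.\qedhere
$$
\end{proof}

The crossings obtained so far start and end at uncontrolled points. We join them by crossings at smaller scales.

\begin{proposition}\label{prop:glue}
There is a constant $C_2>0$, depending only on $d$, with the following property. Let $L$ be a large integer, $a\geq4\ln^2L$ and $p\geq1/L$. If $z$ satisfies $\mathcal C(L,a,p)$, then with probability at least $1-L^{-2}$,
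$$
T\big(0,\{Le_1\}\cup\Gamma_{L^2}\big)\leq\frac ap\,e^{C_2\sqrt{\ln L}} .
$$
\end{proposition}

\begin{proof}
Let $M=L^2$ and $\Delta=\ln^2M\leq a$. For $x,y\in\Lambda_M$, define
$$
U(x,y)=T\big(x,\{y\}\cup\Gamma_M\big)+\Delta .
$$
On $\Omega_M$ we have $U\geq0$ and
\begin{equation}\label{eq:U}
U(x,w)\leq U(x,y)+U(y,w).
\end{equation}
Indeed, if the minimum in $U(x,y)$ is attained on $\Gamma_M$, then $U(x,w)\leq U(x,y)$. If it is attained at $y$, then (\ref{eq:U}) follows from (\ref{eq:Omega}).

Let $m=\lceil e^{\sqrt{\ln L}}\rceil$ and $\ell_j=m^j$. Let $J\leq\sqrt{\ln L}+1$ be the first index with $\ell_J\geq L$. Consider an integer $r\in[m,L]$ and the index $j$ with $\ell_j\leq r<\ell_{j+1}$. We can cover $\Lambda_r$ by $Cm^d$ translates of $\Lambda_{\ell_j}$, and $\Gamma_r$ by $Cm^d$ cubes $v+\Lambda_{2\ell_j}$ with $|v|=r$. By $\mathcal C(L,a,p)$, a union bound and translation invariance, there is a deterministic $v(r)\in\Z^d$ with $|v(r)|=r$ and
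$$
\P\big(T(\Lambda_{\ell_j},v(r)+\Lambda_{3\ell_j})\leq a\big)\geq p':=c\,m^{-2d}p\geq1/M .
$$
The same holds for every image $v$ of $v(r)$ under permutations and sign changes of the coordinates.

We apply lemma \ref{lem:boost} to $A=w+\Lambda_{\ell_j}$ and $B=(w+v+\Lambda_{3\ell_j})\cup\Gamma_M$, for all such $r$ and $v$ and all $w\in\Lambda_{M/2}$. With probability at least $1-L^{-2}$, the event $\Omega_M$ occurs and, for all these $r,v,w$,
\begin{equation}\label{eq:jump}
\min_{x'\in w+\Lambda_{\ell_j},\ y'\in w+v+\Lambda_{3\ell_j}}U(x',y')\leq b:=31a\Delta/p' .
\end{equation}
We work on this event. For $1\leq j\leq J$, let
$$
U_j=\max\big\{U(x,y):\ x,y\in\Lambda_{5dL(J-j+1)},\ |x-y|\leq\min(\ell_j,L)\big\}.
$$
All these boxes lie in $\Lambda_{M/2}$ for large $L$. By (\ref{eq:Omega}) and (\ref{eq:U}), $U_1\leq2dm\Delta$.

Let $j<J$ and take $x,y$ as in the definition of $U_{j+1}$. For each coordinate $i$, put $r=\lfloor|y_i-x_i|/2\rfloor<\ell_{j+1}$. If $r\geq\ell_j$, two suitable images of $v(r)$ add up to $2r\,{\rm sgn}(y_i-x_i)e_i$. If $r<\ell_j$, we leave this coordinate alone. This produces points $x=w_0,w_1,\dots,w_n$, with $n\leq2d$ and $|w_n-y|\leq2\ell_j$, whose increments are such images.

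By (\ref{eq:jump}), we can go from $w_k$ to $w_{k+1}$ with one step of cost at most $b$ and four steps of length at most $\ell_j$. Two more short steps lead from $w_n$ to $y$. All the points used are within distance $5dL$ of $x$, so (\ref{eq:U}) gives
$$
U_{j+1}\leq(8d+2)U_j+2db .
$$
Hence $U(0,Le_1)\leq U_J\leq(8d+2)^J(2dm\Delta+b)$. For large $L$ this is at most $ap^{-1}e^{C_2\sqrt{\ln L}}$.
\end{proof}

\noindent{\it Proof of theorem \ref{th:main}.}
Let $E\notin\Sl$ be admissible. By corollary \ref{cor:cross}, proposition \ref{prop:glue} and the Borel--Cantelli lemma, a.s. for all large $L$,
$$
\sup_{|x|\geq L}|G_E(0,x)|\geq\exp\Big(-\frac{4\ln^2L}{p_0}\,e^{C_2\sqrt{\ln L}}\Big).
$$
Let $\mathcal P$ be the set of pairs $(E,f)$ such that either $E\in\Sl$, or for every $C>C_2$ one has $\sup_{|x|\geq L}|f(x)|\geq\exp(-e^{C\sqrt{\ln L}})$ for all large $L$. This set satisfies the assumptions of lemma \ref{lem:transfer}. We obtain (\ref{eq:slow}) with $C_d=C_2+1$.

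Since $e^{C_d\sqrt{\ln L}}=o(L^\delta)$ for every $\delta>0$, (a) implies (c). It was recalled in the introduction that (c) implies (b), and (b) clearly implies (a).
\qed

\section{The localization length}

For $E\in\Sl$, let $\tau_E(x)=\E\,T(0,x)$, computed at $z=E$. By (\ref{eq:m2}),
$$
\tau_E(x+y)\leq\tau_E(x)+\tau_E(y)+C_3,
$$
where $C_3$ depends only on $\|\rho\|_\infty$. The function $\tau_E$ is invariant under the lattice symmetries, and it is at most $C(1+|x|)$ by (\ref{eq:L2}). Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\tau_E(x)\geq-\frac1s\ln\E|G_E(0,x)|^s,
\end{equation}
so $\tau_E$ grows at least linearly. By the standard properties of subadditive functions on $\Z^d$, there is a norm $\gamma_E$ on $\R^d$ such that for $x\in\Z^d$,
\begin{equation}\label{eq:gamma}
\gamma_E(x)=\inf_{n\geq1}\frac{\tau_E(nx)+C_3}{n},\qquad\tau_E(x)=\gamma_E(x)+o(|x|).
\end{equation}
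In the next two statements, constants may depend on $E$.

\begin{lemma}\label{lem:lln}
Let $z=E\in\Sl$. For every $\eps>0$, the probability that $T(0,x)>\gamma_E(x)+\eps|x|$ is negligible as $|x|\to\infty$. Moreover, $(T(0,x)-\gamma_E(x))/|x|\to0$ in $L^1$.
\end{lemma}

\begin{proof}
Let $L=|x|$ and $k=\lfloor\sqrt L\rfloor$. Choose lattice points $0=x_0,\dots,x_k=x$ with $|x_i-ix/k|\leq1$. On $\Omega_{2L}$,
$$
T(0,x)\leq\sum_{i<k}T(x_i,x_{i+1})+k\ln^2(2L),\qquad|T(x_i,x_{i+1})|\leq C\sqrt L\ln^2L .
$$
Let $B_i=x_i+\Lambda_{L^{2/3}}$. By (\ref{eq:res}), (\ref{eq:apriori}), (\ref{eq:fm}) and the Cauchy--Schwarz inequality,
$$
\E\big|G(x_i,x_{i+1})-G^{B_i}(x_i,x_{i+1})\big|^{s/2}\leq CL^de^{-cL^{2/3}} .
$$
Let $T_i$ be $-\ln|G^{B_i}(x_i,x_{i+1})|$, truncated at $\pm L^{0.51}$. The last two displays show that $|T_i-T(x_i,x_{i+1})|\leq1$ for all $i$, outside an event of negligible probability. With (\ref{eq:L2}) and (\ref{eq:gamma}), this gives $\sum_i\E T_i=\gamma_E(x)+o(L)$.

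Split the indices into residue classes modulo $q=\lceil3L^{1/6}\rceil$. Within a class the boxes $B_i$ are disjoint, so the $O(L^{1/3})$ variables $T_i$ are independent. By Hoeffding's inequality, their sum exceeds its mean by $\eps L/(2q)$ with probability at most $\exp(-c\eps^2L^{0.3})$. This proves the first claim.

By (\ref{eq:L2}), the positive part of $(T(0,x)-\gamma_E(x))/|x|$ then tends to zero in $L^1$. The mean tends to zero by (\ref{eq:gamma}), and the second claim follows.
\end{proof}

We now show that the cascade bound becomes exact as $s\downarrow0$. Since its branching number is bounded, convergence in probability can replace the concentration inequality used in \cite{CV}.

\begin{theorem}\label{th:varfor}
Let $E\in\Sl$ and $\eps\in(0,1/5)$. There are $s,C>0$ such that, for all admissible $z$ close to $E$ and all $x\in\Z^d$,
\begin{equation}\label{eq:sharp}
\E|G_z(0,x)|^s\leq Ce^{-s(1-5\eps)\gamma_E(x)} .
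\end{equation}
Consequently,
$$
\gamma_E(x)=-\lim_{s\downarrow0}\ \limsup_{n\to\infty}\frac1{sn}\ln\E|G_E(0,nx)|^s .
$$
\end{theorem}

\begin{proof}
We use the notations of section 3 with $N=\gamma_E$ and $z=E$. We first claim that
\begin{equation}\label{eq:Xsmall}
\P\big(X_L>e^{-(1-\eps)L}\big)\underset{L\to\infty}{\longrightarrow}0 .
\end{equation}
Fix a small $\delta>0$ and a box $\Lambda_M\supset Q+\Gamma(D)$ with $M$ of order $L$. Choose a $\delta L$-net of $\Lambda_M$ whose cardinality is bounded in $L$. With probability tending to one, $\Omega_M$ occurs and
\begin{align*}
T(x,x')&\leq C\delta L&&\text{for all }x,x'\in\Lambda_M\text{ with }|x-x'|\leq\delta L,\\
T(x',y')&\geq\gamma_E(y'-x')-\delta L&&\text{for all }x',y'\text{ in the net},
\end{align*}
where $C$ does not depend on $\delta$. The first line follows from (\ref{eq:Omega}) when $|x-x'|\leq\sqrt L$, and from lemma \ref{lem:lln} and a union bound otherwise. The second follows from the $L^1$ convergence in that lemma.

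Let $x\in Q$ and $y\in x+\Gamma(D)$, so that $\gamma_E(y-x)\geq L-C$. If $x',y'$ are the nearest points of the net, then for large $L$,
$$
T(x,y)\geq T(x',y')-2C\delta L-2\ln^2M\geq(1-C'\delta)L .
$$
For $\delta$ small enough, this and (\ref{eq:XT}) prove (\ref{eq:Xsmall}).

Now choose $t$ with $K<e^{\eps t}$ and take $s=t/L$. Then $L^{C_1s}\to1$, and $\E X_L^{4s}$ stays bounded by (\ref{eq:Xmom}). By (\ref{eq:Xsmall}) and the Cauchy--Schwarz inequality,
$$
\limsup_{L\to\infty}\kappa(E)\leq Ke^{-(1-\eps)t}<e^{-(1-2\eps)t}.
$$
Fix a large $L$. By continuity, $\kappa(z)\leq e^{-(1-2\eps)sL}$ for $z$ near $E$. Since $(1-2\eps)/(1+3\eps)\geq1-5\eps$, theorem \ref{th:cascade} gives (\ref{eq:sharp}) for $z\in\C^+$, and Fatou's lemma extends it to real $z$.

The last formula follows from (\ref{eq:sharp}), (\ref{eq:jensen}) and the monotonicity of $s\mapsto(\E|G|^s)^{1/s}$.
\end{proof}

\noindent{\it Proof of theorem \ref{th:length}.}
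We first prove continuity at a point $E\in\Sl$. It is enough to consider $x\in\Z^d$. By (\ref{eq:sharp}) and (\ref{eq:jensen}), $\gamma_{E'}\geq(1-5\eps)\gamma_E$ for $E'$ near $E$, which is lower semicontinuity. Next,
$$
|G_{E'}(0,x)-G_E(0,x)|\leq|E'-E|\,\|G_{E'}\delta_0\|\,\|G_E\delta_x\|,
$$
and these norms are tight as $E'\to E$, by (\ref{eq:fm}). Together with (\ref{eq:L2}), this gives $\tau_{E'}(x)\to\tau_E(x)$. Upper semicontinuity then follows from the infimum in (\ref{eq:gamma}).

We turn to continuity at a point $E\notin\Sl$. By symmetry, it suffices to show that $\gamma_{E'}(e_1)\to0$ as $E'\to E$ within $\Sl$. Fix $p\in(0,p_0]$, then a large integer $L_1\geq1/p$. For $k\geq1$, put
$$
L_{k+1}=L_k^2,\qquad a_k=e^{3C_2\sqrt{\ln L_k}} .
$$
Since $3\sqrt2>4$, we have $p^{-1}a_ke^{C_2\sqrt{\ln L_k}}\leq a_{k+1}/2$ for all $k$ when $L_1$ is large. By corollary \ref{cor:cross}, every $E'\in\Sl$ close enough to $E$ satisfies $\mathcal C(L_1,a_1,p)$. We take $z=E'$ and consider the inequality
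\begin{equation}\label{eq:alt}
\P\big(T(0,\Gamma_{L_{k+1}})\leq a_{k+1}/2\big)\geq2p .
\end{equation}
On $\Omega_{L_{k+1}}$, formula (\ref{eq:green}) with $S=\Lambda_r$ shows that
$$
T(0,\Gamma_r)\leq T(0,\Gamma_{L_{k+1}})+2\ln^2L_{k+1}\qquad\text{for all }r<L_{k+1}.
$$
So (\ref{eq:alt}) implies $\mathcal C(L_{k+1},a_{k+1},p)$. But (\ref{eq:alt}) fails for large $k$, by (\ref{eq:fm}) and Markov's inequality.

Let $k$ be the first index at which it fails. Then $\mathcal C(L_k,a_k,p)$ holds, and proposition \ref{prop:glue} gives
$$
\P\big(T(0,L_ke_1)>a_{k+1}\big)\leq2p+L_k^{-2}\leq3p .
$$
By (\ref{eq:gamma}), (\ref{eq:L2}) and the Cauchy--Schwarz inequality,
$$
\gamma_{E'}(e_1)\leq\frac{a_{k+1}+C_3}{L_k}+C\sqrt p,
$$
where $C$ does not depend on $E'$. The first term tends to zero as $L_1\to\infty$, uniformly in $k$. As $p$ is arbitrary, continuity at $E$ follows.

Finally, let $E\in\Sl$. Lemma \ref{lem:lln}, the bound (\ref{eq:sharp}) and the Borel--Cantelli lemma show that a.s.
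$$
\ln|G_E(0,x)|=-\gamma_E(x)+o(|x|).
$$
We apply lemma \ref{lem:transfer} to the set of pairs $(E,f)$ such that $E\notin\Sl$ or $\ln|f(x)|=-\gamma_E(x)+o(|x|)$. This set is Borel because $\gamma$ is continuous, and we obtain (\ref{eq:shape}).
\qed

\end{document}
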